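# Galois groups of generic quiver representations and of Schubert problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be the generic representation of a quiver with a given dimension vector, in characteristic zero. For certain dimension vectors, $V$ has only finitely many subrepresentations, and these are permuted by the field automorphisms fixing $V$. We determine the resulting Galois group for all quivers and all dimension vectors: it consists of all permutations that preserve inclusions and dimension vectors. This covers the Galois group of every Schubert problem on a Grassmannian. In particular, a primitive Schubert Galois group is a symmetric group acting on the subsets of a fixed size, and a doubly transitive one is the full symmetric group. The group is fully symmetric whenever the Horn inequalities of the problem are strict.

## 1. Introduction

Let $Q$ be a finite quiver, with loops and oriented cycles allowed. Let $K_\circ\subset K$ be algebraically closed fields of characteristic zero, with $K$ of infinite transcendence degree over $K_\circ$.

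Babson, Huisgen-Zimmermann and Thomas [1, Theorem 4.3] showed that the generic properties of an irreducible component of a module variety are displayed by a single module, unique up to the action of $\operatorname{Gal}(K/K_\circ)$. For the variety $\operatorname{Rep}(\alpha)$ of all representations of $Q$ with dimension vector $\alpha$, this module is a representation $V$ whose matrix entries are algebraically independent over $K_\circ$. We study the symmetries of $V$ which come from the same action.

Write $\operatorname{Gr}_\beta(V)$ for the variety of subrepresentations of dimension vector $\beta$. Schofield [13] determined when it is nonempty and when it is finite. In the finite case its cardinality was computed by Crawley-Boevey [4] and by Derksen, Schofield and Weyman [5]. The automorphisms of $K$ fixing $V$ permute its points, and we determine this permutation group.

For star-shaped quivers, the question includes a well-known problem of enumerative geometry, that of finding the Galois groups of Schubert problems on Grassmannians (see the survey [15]). The closest earlier results known to me are the following.

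- Vakil [16] gave a sufficient condition for such a group to contain the alternating group. He also recorded examples, based on a quiver construction of Derksen, in which the group is $S_m$ acting on the subsets of a fixed size.
- Leykin and Sottile [11] obtained full symmetric groups by numerical computation for a range of problems.
- For Grassmannians of $2$-planes the group contains the alternating group [3]. It is doubly transitive for $2$-planes, for $3$-planes, and for problems with only special Schubert conditions [14].
- The problems on $\operatorname{Gr}(4,8)$ and $\operatorname{Gr}(4,9)$ were examined case by case in [14] and [12], where wreath products of symmetric groups appear.

### The general case

Call a subrepresentation $U\subseteq V$ *isolated* if $\operatorname{Hom}(U,V/U)=0$. The isolated subrepresentations are exactly the points of the finite varieties $\operatorname{Gr}_\beta(V)$. They form a finite poset $\mathcal I(V)$. Let $\operatorname{Gal}(V)$ be the group of permutations of $\mathcal I(V)$ induced by the automorphisms of $K$ over $K_\circ(V)$, the field generated by the entries of $V$.

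**Theorem A.** *The group $\operatorname{Gal}(V)$ consists of all automorphisms of the poset $\mathcal I(V)$ that preserve dimension vectors. It has a chain of normal subgroups whose successive quotients are direct products of symmetric groups.*

The symmetric groups in question are identified in Theorem 4.5.

### A single dimension vector

Suppose $\operatorname{Gr}_\beta(V)$ has $N$ points, where $0<N<\infty$. Let $G_\beta\subseteq S_N$ be the group induced on it by $\operatorname{Gal}(V)$. Put $\gamma=\alpha-\beta$, and let $\langle-,-\rangle$ be the Euler form.

**Theorem B.**

(a) *Let $U\in\operatorname{Gr}_\beta(V)$. If $\langle\underline{\dim}\,X,\gamma\rangle>0$ for all subrepresentations $0\ne X\subsetneq U$, then $G_\beta=S_N$.*

(b) *In general there are equivariant surjections*
$$\operatorname{Gr}_\beta(V)=\Omega_s\to\Omega_{s-1}\to\dots\to\Omega_0=\{\mathrm{pt}\}$$
*and integers $1\le c_i\le m_i$ with the following property. The stabilizer of any point of $\Omega_{i-1}$ acts on the fibre above it as $S_{m_i}$ acts on the $c_i$-element subsets of an $m_i$-element set.*

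(c) *If $G_\beta$ is primitive, it is $S_m$ acting on $c$-element subsets, for some $m$ and $c$. If $G_\beta$ is doubly transitive or contains the alternating group, then $G_\beta=S_N$.*

### Schubert calculus

**Theorem C.** *Statements (b) and (c) of Theorem B hold for the Galois group of every Schubert problem on a Grassmannian in characteristic zero. If all Horn inequalities of the problem are strict, the group is the full symmetric group.*

We recall the inequalities in Section 5.

As in Harris's approach to enumerative problems [8], we produce transpositions from ramification. The difficulty is that several subrepresentations may ramify over the same divisor. We show that they then determine the same tangent hyperplane, and deduce that they contain a common semistable subrepresentation which accounts for the ramification (Lemma 3.3).

Our use of the kernel of a generic homomorphism follows Schofield [13]; Belkale [2] uses the same device in Schubert calculus. The numerical counterpart of Theorem B(b), a factorization of $N$, is known for acyclic quivers from the stable decomposition of Derksen and Weyman [6]. We do not treat quivers with relations or positive characteristic.

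The main concepts are in Definitions 2.2, 2.4, 3.1 and 4.1.

## 2. Generic representations and their isolated subrepresentations

The parameter varieties below are defined over $K_\circ$, and their points are taken in $K$. A point of an irreducible variety is *generic* if it lies in no proper closed subset defined over $K_\circ$. Any two generic points are conjugate under $\operatorname{Gal}(K/K_\circ)$.

A representation is *generic* if it is isomorphic to a generic point of its representation space. A pair of representations is *generic* if it is isomorphic to a generic point of the product of the two spaces.

For representations $X,Y$, the map
$$d^X_Y:\ \bigoplus_i\operatorname{Hom}_K(X_i,Y_i)\to\bigoplus_a\operatorname{Hom}_K(X_{s(a)},Y_{t(a)}),\qquad f\mapsto\bigl(Y_af_{s(a)}-f_{t(a)}X_a\bigr)_a$$
has kernel $\operatorname{Hom}(X,Y)$ and cokernel $\operatorname{Ext}(X,Y)$. The difference of their dimensions is the Euler form $\langle X,Y\rangle$. In this form we use representations and dimension vectors interchangeably. Since path algebras are hereditary, we have:

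**(E)** If $X'$ is a subrepresentation of $X$ and $Y'$ is a quotient of $Y$, then $\operatorname{Ext}(X,Y)\to\operatorname{Ext}(X',Y')$ is onto.

Let $\operatorname{ext}(\kappa,\gamma)$ be the minimum of $\dim\operatorname{Ext}(X,Y)$ over $\operatorname{Rep}(\kappa)\times\operatorname{Rep}(\gamma)$. It is attained at generic pairs. We use the following part of Schofield's theorem [13, Theorem 5.4].

**(S)** If $\operatorname{ext}(\kappa,\gamma)>0$, then every representation of dimension vector $\kappa$ has a subrepresentation $C$ with $\langle C,\gamma\rangle<0$. Dually, every representation of dimension vector $\gamma$ has a quotient $C'$ with $\langle\kappa,C'\rangle<0$.

### 2.A. Incidence varieties

For $\alpha=\beta+\gamma$, put
$$Z_\beta=\{(M,U)\mid M\in\operatorname{Rep}(\alpha),\ U\in\operatorname{Gr}_\beta(M)\}.$$
This is a vector bundle over a product of Grassmannians. It is therefore smooth and irreducible, of dimension $\dim\operatorname{Rep}(\alpha)+\langle\beta,\gamma\rangle$. The projection $\pi_\beta:Z_\beta\to\operatorname{Rep}(\alpha)$ is proper.

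Each coordinate splitting $K^\alpha=K^\beta\oplus K^\gamma$ gives a chart of $Z_\beta$ with affine coordinates $(\varphi,X,Y,\xi)$. Here $U$ is the graph of the graded linear map $\varphi:K^\beta\to K^\gamma$, and
$$M_a=\begin{pmatrix}1&0\\ \varphi_{t(a)}&1\end{pmatrix}\begin{pmatrix}X_a&\xi_a\\0&Y_a\end{pmatrix}\begin{pmatrix}1&0\\ -\varphi_{s(a)}&1\end{pmatrix}.$$
Thus $X\cong U$ and $Y\cong M/U$. These charts cover $Z_\beta$. The following facts are standard; compare [13].

**Observation 2.1.**

(a) *The differential of $\pi_\beta$ at $(M,U)$ has kernel $\operatorname{Hom}(U,M/U)$. Its image is the kernel of the natural surjection from the vector space $\operatorname{Rep}(\alpha)$ onto $\operatorname{Ext}(U,M/U)$. If $\langle\beta,\gamma\rangle=0$, the Jacobian of $\pi_\beta$ in a chart is $\pm\det d^X_Y$.*

(b) *Every component of $\operatorname{Gr}_\beta(M)$ has dimension at least $\langle\beta,\gamma\rangle$.*

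(c) *If $M$ is generic, then $\operatorname{Ext}(U,M/U)=0$ for every subrepresentation $U$.*

*Proof.* Differentiating the chart gives (a). Part (b) is the bound on fibre dimensions. Part (c) follows from (a) and generic smoothness. ∎

From now on, $V$ is a generic point of $\operatorname{Rep}(\alpha)$.

**Definition 2.2.** A subrepresentation $U\subseteq V$ is *isolated* if $\operatorname{Hom}(U,V/U)=0$. Its dimension vector is then called *finite* for $\alpha$.

**Observation 2.3.** *Let $U$ be isolated, of dimension vector $\beta$, and let $\gamma=\alpha-\beta$.*

(a) *We have $\langle\beta,\gamma\rangle=0=\operatorname{ext}(\beta,\gamma)$. The set $\operatorname{Gr}_\beta(V)$ is finite, consists of isolated subrepresentations, and is a single $\operatorname{Gal}(V)$-orbit.*

(b) *The pair $(U,V/U)$ is generic. The $K_\circ$-automorphisms of $K$ which fix $V$ and $U$ induce all of $\operatorname{Gal}(V/U)$.*

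*Proof.* The equalities follow from 2.1(c). So $\pi_\beta$ is a dominant map between varieties of equal dimension, and all points above $V$ are generic in $Z_\beta$. This gives (a).

In particular, the chart coordinates $(\varphi,X,Y,\xi)$ of $(V,U)$ are algebraically independent. Hence $K_\circ(V,U)$ is purely transcendental over $K_\circ(Y)$, which gives (b). ∎

Conversely, 2.1(b) and (c) show that every point of a finite $\operatorname{Gr}_\beta(V)$ is isolated.

### 2.B. Constant and variable stable factors

**Definition 2.4.** For a dimension vector $\zeta$, let $\mathcal S(\zeta)$ be the category of representations $X$ such that $\langle X,\zeta\rangle=0$ and $\langle X',\zeta\rangle\ge0$ for all $X'\subseteq X$. This is a category of semistable representations in the sense of King [9], so it is abelian of finite length.

The subobjects of $X$ in $\mathcal S(\zeta)$ are the subrepresentations $X'$ with $\langle X',\zeta\rangle=0$. We call them *$\zeta$-subobjects*. Simple objects are called *$\zeta$-stable*, and composition factors are called *$\zeta$-factors*.

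A representation is *constant* if it is isomorphic to one defined over $K_\circ$, and *variable* otherwise. An object $L$ of $\mathcal S(\zeta)$ is *$\zeta$-local* if it has a unique maximal proper $\zeta$-subobject and the corresponding quotient is variable.

**Observation 2.5.** *Let $F$ have dimension vector $\zeta$.*

(a) *If $\operatorname{Ext}(X,F)=0$, then $\langle X',\zeta\rangle\ge0$ for all $X'\subseteq X$.*

(b) *For $X\in\mathcal S(\zeta)$, the following are equivalent: $\operatorname{Hom}(X,F)=0$; $\operatorname{Ext}(X,F)=0$; and $\operatorname{Ext}(P,F)=0$ for all $\zeta$-factors $P$ of $X$.*

(c) *If $X\in\mathcal S(\zeta)$ is defined over an algebraically closed subfield of $K$, then so are its $\zeta$-factors, up to isomorphism.*

*Proof.* Part (a) follows from (E). For (b), a composition series makes the square matrix $d^X_F$ block triangular, with square diagonal blocks $d^P_F$. For (c), the existence of a subrepresentation of given dimension vector is unaffected by an extension of algebraically closed fields. ∎

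In particular, an isolated $U$ belongs to $\mathcal S(\gamma)$ for $\gamma=\underline{\dim}\,V/U$.

**Lemma 2.6.** *If $L$ is $\zeta$-local and $\operatorname{ext}(\varepsilon,\zeta)=0$, then $\langle L,\varepsilon\rangle\le0$.*

*Proof.* Let $P$ be the $\zeta$-stable quotient of $L$. It is defined over an algebraically closed field $k_1$ of finite transcendence degree over $K_\circ$. Choose $E\in\operatorname{Rep}(\varepsilon)$ with entries algebraically independent over $k_1$. Let $k_2$ be the algebraic closure of $K_\circ(E)$, so that $k_1\cap k_2=K_\circ$. It suffices to show that $\operatorname{Hom}(L,E)=0$.

By 2.5(a), all subrepresentations $E'\subseteq E$ satisfy $\langle E',\zeta\rangle\ge0$. Those for which equality holds are therefore closed under sums. The largest of them, $E^*$, belongs to $\mathcal S(\zeta)$. By uniqueness it is defined over $k_2$.

Suppose that $I\ne0$ is the image of a map $L\to E$. As a quotient of $L$, it satisfies $\langle I,\zeta\rangle\le0$. Hence $I$ is a $\zeta$-subobject of $E^*$, and $P$ is a $\zeta$-factor of $E^*$.

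By 2.5(c), the orbit closure of $P$ is then defined over $k_2$ as well as over $k_1$. So it is defined over $K_\circ$. Its $K_\circ$-points are dense, and therefore one of them lies in the orbit. This makes $P$ constant, a contradiction. ∎

**Lemma 2.7.** *Let $U$ be isolated and $\gamma=\underline{\dim}\,V/U$. Let $L\subseteq X$ be $\gamma$-subobjects of $U$, where $L$ is $\gamma$-local. Then $\operatorname{Hom}(L,V/X)=0$.*

*Proof.* By 2.5(b), we have $\operatorname{Hom}(L,V/U)=0$ and $\operatorname{Ext}(U/X,V/U)=0$. Lemma 2.6 thus gives $\langle L,U/X\rangle\le0$.

Since $U$ is generic, 2.1(c) and (E) give $\operatorname{Ext}(L,U/X)=0$. Hence $\operatorname{Hom}(L,U/X)=0$ as well, and the claim follows. ∎

## 3. Ramification

Let $V_0$ be a generic point of a prime divisor $\Delta\subset\operatorname{Rep}(\alpha)$, and let $\beta$ be finite for $\alpha$. The set $\pi_\beta^{-1}(\Delta)$ is a proper closed subset of $Z_\beta$. So $\operatorname{Gr}_\beta(V_0)$ is finite, and each of its points is a generic point of a prime divisor of $Z_\beta$.

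**Definition 3.1.** A subrepresentation $U_0\subseteq V_0$ is *ramified* if its dimension vector is finite for $\alpha$ and $\operatorname{Ext}(U_0,V_0/U_0)\ne0$.

We use two standard facts about the finite Galois extension of $K_\circ(V)$ with group $\operatorname{Gal}(V)$; see [7].

- The inertia groups above $\Delta$ are cyclic. The cycles of a generator on $\operatorname{Gr}_\beta(V)$ correspond to the points of $\operatorname{Gr}_\beta(V_0)$. The length of a cycle is the ramification index, which is one more than the order of vanishing of the Jacobian along the corresponding divisor.
- The inertia groups above all prime divisors generate $\operatorname{Gal}(V)$. This follows from purity of the branch locus and the simple connectedness of affine space in characteristic zero.

### 3.A. One ramified subrepresentation

**Lemma 3.2.** *Let $U_0\subseteq V_0$ be ramified, and put $W_0=V_0/U_0$.*

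(a) *The kernel of $\operatorname{Rep}(\alpha)\to\operatorname{Ext}(U_0,W_0)$ is the tangent hyperplane $T_{V_0}\Delta$.*

(b) *Each of $U_0$ and $W_0$ is a generic representation.*

(c) *The ramification index is $2$.*

*Proof.* Let $\beta,\gamma$ be the dimension vectors of $U_0,W_0$. Let $R\subset Z_\beta$ be the prime divisor with generic point $(V_0,U_0)$.

Since $R\to\Delta$ is generically smooth, the image of the differential of $\pi_\beta$ contains $T_{V_0}\Delta$. By 2.1(a), the differential is not onto. This proves (a). It also shows that $\operatorname{Ext}(U_0,W_0)$ and $\operatorname{Hom}(U_0,W_0)$ are one-dimensional.

In a chart, $R$ is defined by an irreducible factor $h$ of the polynomial $d=\det d^X_Y$ on $\operatorname{Rep}(\beta)\times\operatorname{Rep}(\gamma)$. We identify $(U_0,W_0)$ with a generic point of the hypersurface $\{h=0\}$. Let $f$ span $\operatorname{Hom}(U_0,W_0)$.

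Suppose that $h$ involves the variables $X$. Then $\{h=0\}$ dominates $\operatorname{Rep}(\gamma)$, so $W_0$ is generic. We claim that
$$\operatorname{Ext}(\ker f,W_0)=0.\tag{1}$$

Let $\mathcal X$ be the variety of triples $(X,Y,g)$, where $g:X\to Y$ is a homomorphism with the same rank vector as $f$. It is a vector bundle over the homogeneous variety of graded linear maps of that rank, so it is irreducible. Its image in $\operatorname{Rep}(\beta)\times\operatorname{Rep}(\gamma)$ lies in $\{d=0\}$ and contains $(U_0,W_0)$. The image is therefore dense in $\{h=0\}$. Hence $\mathcal X$ has a generic point of the form $(U_0,W_0,cf)$ with $c\in K^*$.

If (1) fails, semicontinuity gives $\operatorname{Ext}(\ker g,Y)\ne0$ throughout $\mathcal X$. Apply this to the evident maps $X'\oplus\operatorname{im}f\to W_0$, where $X'$ is any representation of dimension vector $\kappa=\underline{\dim}\ker f$. We find that $\operatorname{Ext}(X',W_0)\ne0$ for all such $X'$. As $W_0$ is generic, $\operatorname{ext}(\kappa,\gamma)>0$.

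By (S), there is $C\subseteq\ker f$ with $\langle C,\gamma\rangle<0$. Then $\langle U_0/C,\gamma\rangle>0$. By 2.1(b), $V_0/C$ has infinitely many subrepresentations with the dimension vector of $U_0/C$. This contradicts the finiteness of $\operatorname{Gr}_\beta(V_0)$, and (1) follows.

The matrix $d^{U_0}_{W_0}$ has corank one. So the derivative of $d$ in a direction $\dot Y\in\operatorname{Rep}(\gamma)$ is nonzero exactly when $(\dot Y_af_{s(a)})_a$ has nonzero class in $\operatorname{Ext}(U_0,W_0)$. As $\dot Y$ varies, these classes fill the image of $\operatorname{Ext}(\operatorname{im}f,W_0)$. By (1), this image is all of $\operatorname{Ext}(U_0,W_0)$. Thus some derivative of $d$ in the variables $Y$ is nonzero at $(U_0,W_0)$. It follows that $h$ is a simple factor of $d$ and involves $Y$.

Now pass to the opposite quiver. We obtain the dual statement: if $h$ involves $Y$, then $U_0$ is generic, and $h$ is a simple factor of $d$ which involves $X$. Since $h$ involves at least one of the two sets of variables, it involves both. This proves (b) and (c). ∎

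### 3.B. Two ramified subrepresentations

In the next lemma, $U_0$ and $U_0'$ may have different dimension vectors.

**Lemma 3.3.** *Let $U_0,U_0'\subseteq V_0$ be ramified. Put $W_0=V_0/U_0$ and $\gamma=\underline{\dim}\,W_0$. Then $U_0\in\mathcal S(\gamma)$, and $U_0$ has a $\gamma$-subobject $L\subseteq U_0\cap U_0'$ with $\operatorname{Ext}(L,W_0)\ne0$.*

*Proof.* Since $U_0$ is generic by 3.2(b), it lies in $\mathcal S(\gamma)$. Put
$$D=U_0\cap U_0',\qquad F=V_0/(U_0+U_0'),$$
and let $\delta,\zeta$ be their dimension vectors.

**Step 1: $\operatorname{Ext}(D,F)\ne0$.** Let $\lambda$ be a linear form on $\operatorname{Rep}(\alpha)$ with kernel $T_{V_0}\Delta$. By 3.2(a), $\lambda$ vanishes on the tuples of matrices preserving $U_0$, on those preserving $U_0'$, and on the image of $d^{V_0}_{V_0}$.

In a basis adapted to both subspaces, one sees that the first two spaces span the space of tuples sending $D$ into $U_0+U_0'$. So $\lambda$ descends to a nonzero form on $\bigoplus_a\operatorname{Hom}_K(D_{s(a)},F_{t(a)})$. Every graded linear map $D\to F$ is induced by a graded linear endomorphism of $V_0$. Hence this form vanishes on the image of $d^D_F$.

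**Step 2: $D\in\mathcal S(\zeta)$.** By 3.2(b), there is $\phi\in\operatorname{Gal}(K/K_\circ)$ such that the pair $(\phi U_0,W_0)$ is generic. Then $\operatorname{Ext}(\phi U_0,W_0)=0$, and (E) gives
$$\operatorname{Ext}(\phi D,F)=0.\tag{2}$$
So $\operatorname{ext}(\delta,\zeta)=0$, and $\langle D',\zeta\rangle\ge0$ for all $D'\subseteq D$.

It remains to show that $\langle\delta,\zeta\rangle=0$. Consider the variety $\mathcal Y$ of triples $(M,U,U')$, where $U,U'$ are subrepresentations of $M\in\operatorname{Rep}(\alpha)$ and $U,U',U\cap U'$ have the dimension vectors of $U_0,U_0',D$. It is a vector bundle over a $\operatorname{GL}(\alpha)$-orbit of pairs of graded subspaces, so it is irreducible. Counting matrix blocks gives
$$\dim\mathcal Y-\dim\operatorname{Rep}(\alpha)=\langle U_0,V_0/U_0\rangle+\langle U_0',V_0/U_0'\rangle-\langle\delta,\zeta\rangle=-\langle\delta,\zeta\rangle .$$

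If $\langle\delta,\zeta\rangle>0$, then $\dim\mathcal Y\le\dim\Delta$, so $(V_0,U_0,U_0')$ is generic in $\mathcal Y$. The blocks describing $D$ and $F$ are independent fibre coordinates on $\mathcal Y$. Hence $(D,F)$ is a generic pair, and $\operatorname{Ext}(D,F)=0$. This contradicts Step 1.

**Step 3: construction of $L$.** Choose a minimal $\zeta$-subobject $L\subseteq D$ with $\operatorname{Ext}(L,F)\ne0$. By 2.5(b), $L$ is not the sum of two proper $\zeta$-subobjects. So it has a unique maximal proper one, and the quotient $P$ satisfies $\operatorname{Ext}(P,F)\ne0$.

If $P$ were constant, it would also be a $\zeta$-factor of $\phi D$, contrary to (2) and 2.5(b). Therefore $L$ is $\zeta$-local.

The generic representation $W_0$ has $F$ as a quotient, so $\operatorname{ext}(\gamma-\zeta,\zeta)=0$ by 2.1(c). Lemma 2.6 gives
$$\langle L,\gamma\rangle=\langle L,\gamma-\zeta\rangle\le0 .$$
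Since $U_0\in\mathcal S(\gamma)$, equality holds, and $L$ is a $\gamma$-subobject of $U_0$. Finally, $\operatorname{Ext}(L,W_0)\ne0$ by (E). ∎

### 3.C. The two extreme cases

**Proposition 3.4.** *Let $U\subseteq V$ be isolated, of dimension vector $\beta=\alpha-\gamma$.*

(a) *If $U$ is $\gamma$-stable, then $G_\beta$ is the full symmetric group on $\operatorname{Gr}_\beta(V)$.*

(b) *If all $\gamma$-factors of $U$ are constant, then $\operatorname{Gr}_\beta(V)=\{U\}$.*

*Proof.* Let $U_0\in\operatorname{Gr}_\beta(V_0)$ be ramified over some divisor. By 3.2(b), $U_0$ is isomorphic to a Galois conjugate of $U$. Likewise, $W_0=V_0/U_0$ is isomorphic to a Galois conjugate of $V/U$.

(a) Here $U_0$ is $\gamma$-stable, so the subobject $L$ of Lemma 3.3 equals $U_0$. Thus $U_0$ is the only ramified point of $\operatorname{Gr}_\beta(V_0)$. By 3.2(c), each inertia group acts either trivially or through a single transposition. A transitive group generated by transpositions is the full symmetric group.

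(b) Each $\gamma$-factor $P$ of $U$ satisfies $\operatorname{Ext}(P,V/U)=0$. Being constant, it also satisfies $\operatorname{Ext}(P,W_0)=0$. Since $U_0$ has the same $\gamma$-factors as $U$, we get $\operatorname{Ext}(U_0,W_0)=0$, a contradiction. So there is no ramification, and the transitive group $G_\beta$ is trivial. ∎

Part (a) is Theorem B(a).

## 4. Atoms and the Galois group

### 4.A. Atoms

**Definition 4.1.** An isolated subrepresentation $A\subseteq V$ is an *atom* if it is $\gamma$-local for $\gamma=\underline{\dim}\,V/A$. Its maximal proper $\gamma$-subobject is denoted by $A^-$. The *class* $\Sigma(A)$ is the set of subrepresentations of $V$ which contain $A^-$ and have the same dimension vector as $A$.

By 2.3(a), whether an isolated subrepresentation is an atom depends only on its dimension vector.

**Lemma 4.2.** *Let $U$ be isolated and $\gamma=\underline{\dim}\,V/U$. Let $U^\flat$ be the sum of those $\gamma$-subobjects of $U$ which are $\gamma$-local.*

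(a) *Each of these subobjects is an atom.*

(b) *The subrepresentation $U^\flat$ is isolated, and $U$ is the only subrepresentation of its dimension vector which contains $U^\flat$.*

*Proof.* (a) Such a subobject $L$ is isolated by Lemma 2.7. Put $\gamma'=\underline{\dim}\,V/L=\gamma+\underline{\dim}\,U/L$.

For $X\subseteq L$, both $\langle X,\gamma\rangle$ and $\langle X,U/L\rangle$ are nonnegative, the latter by 2.1(c) and 2.5(a). So every $\gamma'$-subobject of $L$ is a $\gamma$-subobject. The sum of the proper ones is therefore proper. The quotient of $L$ by this sum has a variable $\gamma$-factor, so it is variable by 2.5(c).

(b) Lemma 2.7, applied with $X=U^\flat$, shows that $U^\flat$ is isolated.

Suppose that $U/U^\flat$ has a variable $\gamma$-factor. Choose a minimal $\gamma$-subobject of $U$ whose image in $U/U^\flat$ has such a factor. By minimality it is $\gamma$-local, and so it lies in $U^\flat$, which is absurd.

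Hence all $\gamma$-factors of $U/U^\flat$ are constant. Now apply 3.4(b) to the isolated subrepresentation $U/U^\flat$ of the generic representation $V/U^\flat$. ∎

**Lemma 4.3.** *Let $A$ be an atom of dimension vector $\delta$.*

(a) *The subrepresentation $A^-$ is isolated.*

(b) *The stabilizer of $A^-$ in $\operatorname{Gal}(V)$ induces the full symmetric group on $\Sigma(A)$. In particular, every $B\in\Sigma(A)$ is an atom with $B^-=A^-$, so the classes partition the set of atoms.*

(c) *If $B\in\operatorname{Gr}_\delta(V)$ contains all atoms properly contained in $A$, then $B\in\Sigma(A)$.*

*Proof.* Put $\gamma=\alpha-\delta$ and $P=A/A^-$.

(a) By 2.5(b), $\operatorname{Hom}(A^-,V/A)=0$. A nonzero map $A^-\to P$ would be onto. A minimal $\gamma$-subobject of $A^-$ mapping onto $P$ would then be $\gamma$-local, contrary to Lemma 2.7. So $\operatorname{Hom}(A^-,P)=0$ as well.

(b) The subrepresentation $P\subseteq V/A^-$ is isolated and $\gamma$-stable. Apply 2.3(b) and 3.4(a).

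(c) Put $X=(A^-)^\flat$. By 4.2(a), $B$ contains $X$. Both $A/X$ and $B/X$ are isolated in $V/X$. By 2.3, some element of $\operatorname{Gal}(V)$ therefore fixes $X$ and sends $A$ to $B$. By 4.2(b), this element fixes $A^-$. Hence $A^-\subseteq B$. ∎

### 4.B. Proof of Theorem A

The next proposition says that the symmetric groups of the various classes act independently.

**Proposition 4.4.** *Let $A\ne B$ be atoms in the same class. Some element of $\operatorname{Gal}(V)$ interchanges $A$ and $B$ and fixes every other isolated subrepresentation of total dimension at most $\dim_KA$.*

*Proof.* Let $\delta$, $\delta^-$, $\gamma$ be the dimension vectors of $A$, $A^-$, $V/A$. We first construct a suitable divisor.

The generic representation $V/A^-$ has at least two subrepresentations of dimension vector $\delta-\delta^-$. So the corresponding cover is ramified over some prime divisor of $\operatorname{Rep}(\alpha-\delta^-)$. Let $Y_0$ be a generic point of that divisor, and let $P_0\subseteq Y_0$ be ramified of dimension vector $\delta-\delta^-$. By 3.2(b), both $P_0$ and $W_0=Y_0/P_0$ are generic.

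In a chart of $Z_{\delta^-}$, take a point $(\varphi,X_0,Y_0,\xi)$ such that the entries of $\varphi,X_0,\xi$ are algebraically independent over $K_\circ(Y_0)$. This is a generic point of a prime divisor of $Z_{\delta^-}$. Let $V_0\supseteq X_0$ be the representation it defines.

Both $\operatorname{Hom}$ and $\operatorname{Ext}$ vanish on the pairs $(A^-,A/A^-)$ and $(A^-,V/A)$. They therefore vanish on the generic pairs $(X_0,P_0)$ and $(X_0,W_0)$, and hence on $(X_0,Y_0)$. So $\pi_{\delta^-}$ is étale at our point. It follows that $V_0$ is a generic point of a prime divisor $\Delta\subset\operatorname{Rep}(\alpha)$.

Let $U_0\subseteq V_0$ be the preimage of $P_0$. It has dimension vector $\delta$, and it is ramified because $\operatorname{Hom}(P_0,W_0)\ne0$. By 3.2(b), $U_0$ is isomorphic to a Galois conjugate of $A$. So it has a unique maximal proper $\gamma$-subobject, of dimension vector $\delta^-$. This subobject must be $X_0$.

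Now let $U_0'\subseteq V_0$ be any ramified subrepresentation, and take $L\subseteq U_0\cap U_0'$ as in Lemma 3.3. Since $\operatorname{Ext}(X_0,W_0)=0$, property (E) shows that $L\not\subseteq X_0$. Thus $L=U_0$, and $U_0\subseteq U_0'$.

Consequently, $U_0$ is the only ramified subrepresentation of total dimension at most $\dim_KA$. By 3.2(c), an inertia generator above $\Delta$ interchanges two points $A_1,A_2$ of $\operatorname{Gr}_\delta(V)$ and fixes all other isolated subrepresentations in that range of dimensions.

In particular it fixes $A_1^-$, so that $A_1^-=A_2^-$. By 2.3(a) and 4.3(b), some element of $\operatorname{Gal}(V)$ sends $(A_1,A_2)$ to $(A,B)$. Conjugating by it completes the proof. ∎

The following result contains Theorem A.

**Theorem 4.5.** *Let $G^{(m)}\subseteq\operatorname{Gal}(V)$ be the normal subgroup fixing all atoms of total dimension less than $m$. Then $G^{(m)}=1$ for large $m$, and*
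$$G^{(m)}/G^{(m+1)}\cong\prod_\Sigma\operatorname{Sym}(\Sigma),$$
*where $\Sigma$ runs through the classes of atoms of total dimension $m$. In particular, $|\operatorname{Gal}(V)|=\prod_\Sigma|\Sigma|!$, the product being taken over all classes.*

*Moreover, every automorphism of the poset $\mathcal I(V)$ which preserves dimension vectors belongs to $\operatorname{Gal}(V)$.*

*Proof.* Let $\Gamma\supseteq\operatorname{Gal}(V)$ be the group of all such automorphisms. It permutes the atoms. Define $\Gamma^{(m)}$ in the same way as $G^{(m)}$.

By Lemma 4.2, an element of $\Gamma$ fixing all atoms is the identity. By 4.3(c), $\Gamma^{(m)}$ preserves each class of atoms of total dimension $m$. So we have injections
$$G^{(m)}/G^{(m+1)}\hookrightarrow\Gamma^{(m)}/\Gamma^{(m+1)}\hookrightarrow\prod_\Sigma\operatorname{Sym}(\Sigma).$$
By Proposition 4.4, the composite is onto. Hence $\operatorname{Gal}(V)$ and $\Gamma$ have the same order. ∎

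Take $K_\circ=\overline{\mathbb Q}$. The automorphisms of $K$ over $\mathbb Q(V)$ also preserve inclusions and dimension vectors. So the Galois group over $\mathbb Q(V)$ is again $\operatorname{Gal}(V)$.

### 4.C. Proof of Theorem B

Part (a) was proved in 3.4. Fix $U\in\operatorname{Gr}_\beta(V)$. We prove (b) by induction on $\dim_KU$, together with the following supplement:
$$c_1+\dots+c_s\ \text{ is the number of variable $\gamma$-factors of } U.\tag{3}$$
The case $U=0$ is trivial. Otherwise, let $X$ be the largest $\gamma$-subobject of $U$ all of whose $\gamma$-factors are constant.

**Case 1: $X\ne0$.** Let $P$ be a $\gamma$-factor of $X$. Maximality of $X$ gives $\operatorname{Hom}(P,U/X)=0$, and 2.5(b) gives $\operatorname{Hom}(P,V/U)=0$. Hence $X$ is isolated, and $\langle P,V/X\rangle\le0$ for all such $P$.

These numbers add up to $\langle X,V/X\rangle=0$, so all of them vanish. A composition series of $X$ in $\mathcal S(\gamma)$ is thus a filtration in $\mathcal S(\underline{\dim}\,V/X)$ with constant quotients.

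By 2.5(c) and 3.4(b), $X$ is the only subrepresentation of its dimension vector. So it is fixed by $\operatorname{Gal}(V)$ and lies in every member of $\operatorname{Gr}_\beta(V)$. By 2.3(b), we may replace $(V,U)$ by $(V/X,U/X)$, and induction applies.

**Case 2: $X=0$.** Choose a $\gamma$-stable subobject $P\subseteq U$, of dimension vector $\delta$. It is variable. By 4.2(a) and its proof, $P$ is an atom with $P^-=0$. So $\operatorname{Gal}(V)$ acts on $\operatorname{Gr}_\delta(V)=\{P_1,\dots,P_m\}$ as $S_m$.

The $P_i$ are $\gamma$-stable, and they are pairwise nonisomorphic because they are isolated. Suppose that $U$ contains exactly $c$ of them. Their sum $Y$ is direct and contains no further $P_i$. It is isolated by Lemma 2.7.

Send each member of $\operatorname{Gr}_\beta(V)$ to the set of those $P_i$ which it contains. This is an equivariant map onto the set of $c$-element subsets of $\operatorname{Gr}_\delta(V)$. The fibre through $U$ is $\operatorname{Gr}_{\beta-c\delta}(V/Y)$. Its stabilizer is the stabilizer of $Y$, which acts on it through all of $\operatorname{Gal}(V/Y)$ by 2.3(b).

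Induction gives a tower for this fibre, and translation by $\operatorname{Gal}(V)$ gives one for every other fibre. This proves (b) and (3).

For (c), a primitive action allows at most one nontrivial step in the tower. So it is the action of $S_m$ on $c$-element subsets. If $2\le c\le m-2$, this action is not doubly transitive, since two distinct subsets can meet in sets of different sizes. In the remaining cases the group is the full symmetric group.

Finally, suppose that $G_\beta$ contains the alternating group. If $N\ge4$, it is doubly transitive. If $N\le3$, it is primitive, and the case $2\le c\le m-2$ cannot occur. Either way, $G_\beta=S_N$. ∎

**Examples 4.6.**

(1) Let $Q$ be a single loop and $\alpha=m$. The atoms are the $m$ eigenlines of a generic matrix, and $\mathcal I(V)$ is the Boolean lattice they generate. So $G_c$ is $S_m$ acting on $c$-element subsets. This is the pattern of Derksen's examples in [16].

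(2) Let $Q$ have vertices $0,1,2$, a loop at $0$, one arrow $0\to2$, and two arrows $1\to2$. Take $\alpha=(p,m,m+1)$ with $p,m\ge2$.

Each eigenline of the loop generates an atom of dimension vector $(1,0,1)$. Modulo such an atom, the two arrows $1\to2$ form a generic pencil of $m\times m$ matrices. This gives $pm$ subrepresentations of dimension vector $\beta=(1,1,2)$.

For $\gamma=\alpha-\beta$ we have $\langle x,\gamma\rangle=(m-1)(x_2-x_0-x_1)$. So the only nonzero proper $\gamma$-subobject of each of these subrepresentations has dimension vector $(1,0,1)$. They are therefore atoms, falling into $p$ classes of size $m$. By Theorem 4.5, $G_\beta=S_m\wr S_p$.

## 5. Schubert problems on Grassmannians

A *Schubert problem* on $\operatorname{Gr}(k,n)$ is a list of partitions $\lambda^1,\dots,\lambda^t$ inside the $k\times(n-k)$ rectangle, with $\sum_j|\lambda^j|=k(n-k)$. Given generic complete flags $F^1,\dots,F^t$ in $K^n$, its *solutions* are the $k$-planes $H$ such that
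$$\dim\bigl(H\cap F^j_{n-k+i-\lambda^j_i}\bigr)\ge i\qquad\text{for all } i,j.$$
We assume that solutions exist. By Kleiman's theorem [10], they are finite in number and lie in the open Schubert cells. The *Galois group* of the problem is the group induced on them by the automorphisms of $K$ over the field of definition of the flags.

The *jump set* of a subspace $S\subseteq K^k$ relative to a complete flag $H_\bullet$ is $\{i\mid S\cap H_i\ne S\cap H_{i-1}\}$. Call a list $I^1,\dots,I^t$ of $r$-element subsets of $\{1,\dots,k\}$ *admissible* if some $r$-plane has these jump sets relative to $t$ generic flags. Equivalently, the corresponding product of Schubert classes on $\operatorname{Gr}(r,k)$ is nonzero. The *Horn inequalities* of the problem (see [2]) are
$$\sum_j\sum_{i\in I^j}\lambda^j_i\le r(n-k)\qquad\text{for } 0<r<k \text{ and all admissible lists.}$$

*Proof of Theorem C.* Let $Q$ be the star with centre $0$ and $t$ arms
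$$(j,1)\to(j,2)\to\dots\to(j,n-1)\to0 .$$
Put $\alpha_0=n$ and $\alpha_{j,l}=l$. Put $\beta_0=k$ and
$$\beta_{j,l}=\#\{i\mid n-k+i-\lambda^j_i\le l\}.$$

The maps of $V$ are injective, and their images in the central space form generic flags $F^j$. If $U\in\operatorname{Gr}_\beta(V)$, its central space $H$ is a solution. Since $H$ lies in the open cells, the space of $U$ at $(j,l)$ is $H\cap F^j_l$. So $\operatorname{Gr}_\beta(V)$ is the set of solutions.

The field $K_\circ(V)$ is purely transcendental over the field of definition of the flags. Hence the Galois group of the problem is $G_\beta$, and Theorems A and B apply.

For the last assertion, let $X\subseteq U$ be a subrepresentation with dimension vector $x$, and suppose that $r=x_0$ satisfies $0<r<k$. As $U$ is generic, the flags induced on $H$ are generic. So the jump sets $I^j$ of the central space of $X$ form an admissible list. Moreover,
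$$x_{j,l}\le\#\{i\in I^j\mid i\le\beta_{j,l}\}.$$

Put $\gamma=\alpha-\beta$ and $\gamma_{j,n}=n-k$. The differences $\gamma_{j,l+1}-\gamma_{j,l}$ are $0$ or $1$. Their sum over all $l<n$ with $\beta_{j,l}\ge i$ equals $\lambda^j_i$. Therefore
$$\langle X,\gamma\rangle=r(n-k)-\sum_{j,l}x_{j,l}(\gamma_{j,l+1}-\gamma_{j,l})\ \ge\ r(n-k)-\sum_j\sum_{i\in I^j}\lambda^j_i .$$

If the Horn inequalities are strict, $X$ is thus not a $\gamma$-subobject. So exactly one $\gamma$-factor of $U$ is nonzero at the centre. The others are representations of quivers of type $A$, and hence are constant. By (3), the tower of Theorem B(b) is either trivial or has a single step with $c_1=1$. So $G_\beta=S_N$. ∎

**Corollary 5.1.** *The Galois group of a Schubert problem on $\operatorname{Gr}(k,n)$ is the full symmetric group in each of the following cases:*

(a) $\min(k,n-k)\le3$;

(b) *each $\lambda^j$ has at most one nonzero part;*

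(c) *Vakil's criterion [16] shows that the group contains the alternating group.*

*Proof.* Problems on projective spaces have one solution, and duality interchanges $k$ and $n-k$. In the remaining cases of (a), and in (b), the group is doubly transitive by Sottile and White [14]. Now apply Theorem C. ∎

The Horn criterion can also be checked directly. We do so for the *simple* Schubert problems, the class studied numerically in [11].

**Corollary 5.2.** *Suppose that $\lambda^1=\lambda$, $\lambda^2=\mu$, and all other partitions consist of a single box. Suppose also that $\lambda_i+\mu_{k+1-i}<n-k$ for all $i$. Then the Galois group is the full symmetric group.*

*Proof.* Let $S\subset K^k$ be an $r$-plane with $0<r<k$. Let $i_1<\dots<i_r$ and $i'_1<\dots<i'_r$ be its jumps relative to the first two of $t$ generic flags. These two flags are opposite, so $i_a+i'_{r+1-a}\ge k+1$. It follows that
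$$\lambda_{i_a}+\mu_{i'_{r+1-a}}\le n-k-1\qquad(1\le a\le r).$$

Each remaining condition contributes $1$ to the Horn sum if $S$ contains the line of the corresponding flag, and $0$ otherwise. These lines are generic, so $S$ contains at most $r$ of them.

Equality in the Horn inequality therefore forces $S$ to be spanned by $r$ of these lines. Then $i_a=i'_a=k-r+a$, and $\lambda_{k-r+a}+\mu_{k+1-a}=n-k-1$ for all $a$. By the hypothesis, $\lambda_a=\lambda_{k-r+a}$ for $1\le a\le r$. So all $k$ parts of $\lambda$ are equal. The same then holds for $\mu$, and $\lambda_1+\mu_1=n-k-1$.

In that case the skew shape between $\lambda$ and the complement of $\mu$ is a single column, so the problem has one solution by Pieri's rule. In all other cases the Horn inequalities are strict, and Theorem C applies. ∎
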